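\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[bookmarks=false]{hyperref}

\title{Von Neumann Orbit Embeddings and Von Neumann's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{{\rm op}}
\newcommand{\ovt}{\,\overline{\otimes}\,}

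\begin{document}

\begin{abstract}
A nonamenable II$_1$ factor need not contain the free group factor $L\F_2$. We prove that it always does once noncommutative coefficients are allowed: a tracial von Neumann algebra $M$ has no amenable direct summand if and only if $M\ovt L\F_2$ contains two unitaries all of whose nontrivial reduced words have zero partial trace over $M$. This is the Gaboriau--Lyons theorem for von Neumann orbit equivalence. It upgrades the measure equivalence embedding of Berendschot and Vaes to an orbit embedding, with a coefficient algebra that does not depend on $M$. We also show that the absence of a hypertrace on a semi-finite von Neumann algebra is always witnessed by an irreducible free group factor acting with a fundamental domain.
\end{abstract}

\maketitle

\section{Introduction}

A countable group is \textit{amenable} if it carries an invariant mean. Groups containing $\F_2$ are nonamenable, and von Neumann's problem asked for the converse. Ol'shanskii showed that the converse is false \cite{Ol80}. Gaboriau and Lyons \cite{GL09} proved that it becomes true in measured group theory: every nonamenable group $\Lambda$ has a free probability measure-preserving action on a space $X$ whose orbits contain those of a free action of $\F_2$.

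The corresponding problem for II$_1$ factors asks whether every nonamenable factor contains $L\F_2$. Here too the answer is negative. By the recent preprint \cite{TF26}, the factor of Thompson's group $F$, which is nonamenable by \cite{OAI26}, contains no copy of $L\F_2$. It is therefore natural to look for a Gaboriau--Lyons theorem for II$_1$ factors.

The setting for such a theorem is \textit{von Neumann equivalence}, the noncommutative form of measure equivalence introduced in \cite{IPR}. It preserves many approximation properties \cite{IPR,Is21}, and has been studied for II$_1$ factors in \cite{BV22,DV25}. The noncommutative form of orbit equivalence is due to Ishan and Wu \cite{IW24}. By \cite[Theorem 3.1]{IW24}, tracial von Neumann algebras $A$ and $M$ are \textit{von Neumann orbit equivalent} when there are a tracial von Neumann algebra $Q$ and a normal $*$-homomorphism $\theta:A\to M\ovt Q$ such that
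\begin{equation}\label{eq:orbit}
(\tau\otimes\id)(\theta(a))=\tau(a)\one,\qquad a\in A,
\end{equation}
and such that $\theta(A)(\one\otimes Q)$ is total in $L^2(M\ovt Q)$. If only \eqref{eq:orbit} is required, we call $\theta$ a \textit{von Neumann orbit embedding of $A$ into $M$ over $Q$}.

For $Q=\mathbb C$ this is a trace-preserving embedding, and for abelian $Q$ it is a measurable family of such embeddings. The Gaboriau--Lyons theorem gives an orbit embedding of $L\F_2$ into $L\Lambda$ over $Q=L^\infty(X)\rtimes\Lambda$, namely $g\mapsto\sum_{s\in\Lambda}\lambda_s\otimes u_s\one_{\{x\,:\,gx=sx\}}$. In that example, \eqref{eq:orbit} says exactly that $\F_2$ acts freely.

The closest earlier result for general factors is due to Berendschot and Vaes \cite[Theorem 5.6]{BV22}. They proved that $L\F_2$ has a \textit{measure equivalence embedding} into every nonamenable II$_1$ factor $M$. This means that $L\F_2$ embeds into a corner $p(M\ovt Q)p$, for some $Q$, so that $pL^2(M\ovt Q)$ is a coarse $L\F_2$-$Q$-bimodule. Condition \eqref{eq:orbit} implies coarseness, since $x\otimes\one$ generates a copy of $L^2(A)\otimes L^2(Q)$ for every unitary $x\in M$. Coarseness, however, does not force any of the partial traces to vanish. For measure spaces one passes from couplings to orbits by cutting up a fundamental domain and moving the pieces. That argument is unavailable when the translates of a fundamental domain do not commute. Our main result is the orbit version of the theorem.

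\begin{thm}\label{main theorem}
Let $(M,\tau)$ be a tracial von Neumann algebra with separable predual. The following are equivalent.
\begin{enumerate}[$($a$)$]
\item $M$ has no amenable direct summand.
\item There are unitaries $U_1,U_2\in M\ovt L\F_2$ such that $(\tau\otimes\id)(w(U_1,U_2))=0$ for every nontrivial $w\in\F_2$.
\item $L\F_2$ has a von Neumann orbit embedding into $M$ over some $Q$.
\end{enumerate}
\end{thm}

The coefficient algebra in (b) cannot be taken amenable. Indeed, $LF$ is McDuff \cite{Jo98} and every amenable $Q$ embeds into the hyperfinite II$_1$ factor \cite{Co76}. So $LF\ovt Q$ embeds into $LF$, and it contains no $L\F_2$ by \cite{TF26}. The same holds for $Q=LF$, because $F$ contains $F\times F$.

Exact vanishing of partial traces is what allows Ishan and Wu to pass to free products and graph products \cite{IW24}. Their argument gives the following.

\begin{cor}\label{cor:graph}
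Let $M$ be a graph product, over a countable simple graph, of tracial von Neumann algebras with separable preduals and no amenable direct summands. Let $\Gamma$ be the graph product of copies of $\F_2$ over the same graph. Then $L\Gamma$ has a von Neumann orbit embedding into $M$.
\end{cor}

If one asks only for a fundamental domain in the sense of \cite{IPR}, the first step of our construction gives more in two other directions. The free group factor can be made irreducible, which corresponds to ergodicity in \cite{GL09}, and amenability can be replaced by any relative version of it.

\begin{thm}\label{thm:relative}
Let $\cM$ be a semi-finite von Neumann algebra with separable predual, and let $M\subset\cM$ be a unital II$_1$ subfactor. Exactly one of the following holds.
\begin{enumerate}[$($a$)$]
\item There is an $M$-central state on $\cM$.
\item There is an irreducible subfactor $L\F_2\subset M\ovt L\F_\infty$ such that the conjugation action of $\F_2$ on $\cM\ovt L\F_\infty$ has a fundamental domain.
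\end{enumerate}
\end{thm}

For $\cM=\cB(L^2M)$ this gives an irreducible form of \cite[Theorem 5.6]{BV22}. For a basic construction $\cM=\langle M,e_N\rangle$ it characterizes amenability of $M$ relative to $N$.

The proof of Theorem \ref{main theorem} has three steps. First, we use operator-valued semicircular elements \cite{Sh99} to build free groups whose partial traces are small and summable in \emph{operator norm}. The estimate is modeled on Haagerup's inequality and its operator-valued form \cite{Ha79,Bu99}. A related use of random linear combinations to produce asymptotic freeness appears in \cite{SG26}. Second, we show that conjugation can create any prescribed small partial traces, up to a proportionally smaller error. Third, we cut $M$ into infinitely many corners and let each corner cancel the error left by the previous ones, as in the proof of the open mapping theorem.

Our results concern embeddings only. We do not decide whether von Neumann equivalence with index one implies von Neumann orbit equivalence, and we do not obtain \eqref{eq:orbit} and irreducibility at the same time.

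\section{Preliminaries and Notations}

All von Neumann algebras in our statements have separable predual, and \cite{Ta02} is our general reference. Faithful normal tracial states are denoted by $\tau$, and corners always carry the normalized trace. We write $E=\tau\otimes\id$ for the partial trace over the first tensor factor. A \textit{symmetry} is a self-adjoint unitary.

Let $U:\Gamma\to\cU(M\ovt Q)$ be a group homomorphism with $E(U_g)=0$ for $g\neq e$. Then $U_g$ has trace zero for $g\ne e$, so $U$ extends to an orbit embedding of $L\Gamma$.

\subsection{Amenability}
We use the following form of Connes' criterion \cite{Co76}, due to Haagerup \cite[Lemma 2.2]{Ha85}. A tracial von Neumann algebra $M$ is amenable if and only if
\[
\Big\|\sum_{i=1}^n u_iz\otimes\overline{u_iz}\Big\|_{\min}=n
\]
for all unitaries $u_1,\dots,u_n\in M$ and all nonzero central projections $z$. If $M$ has no amenable direct summand, then $M$ is diffuse, and no nonzero corner of $M$ has an amenable direct summand.

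For a unitary $v$ with real and imaginary parts $a$ and $b$, we have
\begin{equation}\label{eq:reim}
a^2+b^2=\one,\qquad \tfrac12(vTv^*+v^*Tv)=aTa+bTb.
\end{equation}

\begin{lem}\label{lem:gap}
Suppose that $M$ has no amenable direct summand, and let $\rho>0$. There is a partition of unity into central projections $z$ with the following property. Each $Mz$ contains finitely many self-adjoint elements $x_i$ such that $\sum_ix_i^2=z$ and such that $T\mapsto\sum_ix_iTx_i$ has norm at most $\rho$ on the Hilbert--Schmidt operators on $L^2(Mz)$.
\end{lem}

\begin{proof}
By the criterion, every nonzero central projection dominates a nonzero central projection $z$ for which there are $u_1,\dots,u_n\in\cU(Mz)$ such that $\Psi=\frac1{2n}\sum_i(\Ad u_i+\Ad u_i^*)$ has norm less than $1$ on the Hilbert--Schmidt operators. Choose $k$ with $\|\Psi^k\|\le\rho$. The map $\Psi^k$ is an average of maps $\frac12(\Ad v+\Ad v^*)$, so it has the required form by \eqref{eq:reim}. A maximality argument gives the partition.
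\end{proof}

\subsection{Free products and Fock spaces}\label{sec:fock}
Let $B$ be a tracial von Neumann algebra and put $\widetilde B=B*L\F_\infty$. We recall the standard model of $\widetilde B$ \cite{VDN92,Sh99}. Let $K$ be a Hilbert space with orthonormal basis $(\delta_\mu)$, where $\mu\in\mathbb N\times\{1,2,3\}$, and set
\[
\cF=\bigoplus_{n\geq0}L^2B\otimes(K\otimes L^2B)^{\otimes n}.
\]
We call the $n$th summand \textit{level $n$}. The algebra $B$ acts on the first leg. The operators $\ell_\mu\xi=\hat1\otimes\delta_\mu\otimes\xi$ satisfy
\[
\ell_\mu^*b\,\ell_\nu=\delta_{\mu,\nu}\tau(b)\one,\qquad b\in B,
\]
and $\ell_\mu^*$ vanishes on level $0$. The elements $c_\mu=\ell_\mu+\ell_\mu^*$ form a free semicircular family that is free from $B$. Together with $B$ they generate $\widetilde B$. The trace of $\widetilde B$ is given by the vector $\Omega=\hat1$ in level $0$, and $\cF=L^2\widetilde B$.

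Let $P_0=1$, $P_1(x)=x$ and $P_{n+1}(x)=xP_n(x)-P_{n-1}(x)$. These polynomials form an orthonormal basis for the semicircle law on $[-2,2]$. If $L$ is an isometry, induction gives
\begin{equation}\label{eq:wick}
P_n(L+L^*)=\sum_{a=0}^nL^a(L^*)^{n-a}.
\end{equation}

\subsection{Fundamental domains}
Following \cite{IPR}, a \textit{fundamental domain} for an action $\sigma$ of $\Gamma$ on a von Neumann algebra is a projection $p$ with $\sum_{g\in\Gamma}\sigma_g(p)=\one$. A bimodule is \textit{coarse} if it is contained in a multiple of the tensor product of the two standard modules.

\begin{lem}\label{lem:domain}
Let $(\cN,\Tr)$ be a semi-finite von Neumann algebra of type II containing a unital copy $A$ of $L\F_2$. Let $(W_\alpha)$ be elements of $A$ that form an orthonormal basis of $L^2A$ and span a weakly dense $*$-subalgebra. Suppose that the finite-trace projections $p\in\cN$ with $\sum_\alpha\|pW_\alpha p\|_2^2<\infty$ have supremum $\one$. Then the conjugation action of $\F_2$ on $\cN$ has a fundamental domain.
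\end{lem}

\begin{proof}
For such a projection $p$, put $\Xi=\sum_\alpha W_\alpha\otimes pW_\alpha^*p\in L^2A\otimes L^2\cN$. For $a\in A$ and $y\in\cN$ we have
\[
\langle apy,p\rangle=\Tr(papy)=\langle a\otimes py,\Xi\rangle.
\]
Indeed, both sides are normal in $a$, and they agree for $a=W_\alpha$. Thus $p$ generates a coarse $A$-$\cN$-bimodule. These bimodules span $L^2\cN$, so $L^2\cN\cong r(L^2A\otimes L^2\cN\otimes\ell^2)$ for some projection $r\in A^{\op}\ovt\cN\ovt\cB(\ell^2)$.

Since $A$ is a finite factor, this algebra has the same center as its subalgebra $\cN\ovt\cB(\ell^2)$. On that subalgebra, which is of type II$_\infty$, the extended center-valued trace takes every possible value on projections. Hence $r$ is equivalent to a projection of the form $\one\otimes r'$. It follows that $L^2\cN\cong\ell^2\F_2\otimes\mathcal K$ as bimodules, for some right $\cN$-module $\mathcal K$. The projection onto $\mathbb C\delta_e\otimes\mathcal K$ commutes with the right action, so it belongs to $\cN$. It is a fundamental domain.
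\end{proof}

\begin{lem}\label{lem:mean}
Let $M\subset\cM$ be von Neumann algebras, and let $\varphi$ be an $M$-central state on $\cM$ that is normal on $M$. If $Q$ is tracial and $U:\F_2\to\cU(M\ovt Q)$ is a homomorphism, then the action $\Ad U$ on $\cM\ovt Q$ has no fundamental domain.
\end{lem}

\begin{proof}
The state $\psi=\varphi\circ(\id\otimes\tau)$ on $\cM\ovt Q$ is central for the algebraic tensor product of $M$ and $Q$, and it restricts to a normal trace on $M\ovt Q$. By the Cauchy--Schwarz inequality it is $M\ovt Q$-central. If $p$ were a fundamental domain, then $f\mapsto\psi(\sum_gf(g)U_gpU_g^*)$ would be an invariant mean on $\ell^\infty\F_2$.
\end{proof}

\section{Constructing Orbit Embeddings}

In this section we prove Theorem \ref{main theorem} and Corollary \ref{cor:graph}. Let $M$ and $B$ be tracial. Let $(x_i)_{i\in\mathbb N}$ be self-adjoint elements of $M$ with $\sum_i\|x_i\|^2<\infty$ and $\sum_ix_i^2=\one$. For $j=1,2,3$ define
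\[
L_j=\sum_ix_i\otimes\ell_{(i,j)},\qquad S_j=L_j+L_j^*=\sum_ix_i\otimes c_{(i,j)}\in M\ovt\widetilde B .
\]
The sums converge in norm. Identifying $b\in B$ with $\one\otimes b$, we have
\begin{equation}\label{eq:LL}
L_j^*\,b\,L_k=\delta_{j,k}\tau(b)\one .
\end{equation}
We write $\Phi(T)=\sum_ix_iTx_i$, and $x_a=x_{a_1}\cdots x_{a_m}$ for $a\in\mathbb N^m$. A \textit{reduced product of degree $N$} is an element
\[
W=b_0P_{n_1}(S_{j_1})b_1P_{n_2}(S_{j_2})\cdots P_{n_k}(S_{j_k})b_k,
\]
where $k\ge1$, $n_r\geq1$, $\sum_rn_r=N$ and $b_r\in\cU(B)$, and where $\tau(b_r)=0$ whenever $0<r<k$ and $j_r=j_{r+1}$.

\begin{lem}\label{lem:wick}
Every reduced product $W$ has trace zero. In particular, $S_1,S_2,S_3$ are free semicircular elements. If only finitely many $x_i$ are nonzero, and $\Phi$ has norm at most $\rho$ on the Hilbert--Schmidt operators on $L^2M$, then
\[
\|E(W)\|\leq(N+1)\rho^{N/2}.
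\]
\end{lem}

\begin{proof}
Expand each factor of $W$ using \eqref{eq:wick}. By \eqref{eq:LL}, a monomial vanishes if one of these factors ends with some $L_j^*$ and the next begins with some $L_k$. So $W$ is the sum of the $N+1$ monomials in which every $L_j$ precedes every $L_k^*$. Each of them has the form $b_0YZ^*b_k$, where
\[
Y=L_{k_1}d_1L_{k_2}d_2\cdots L_{k_m}d_m,\qquad d_r\in\cU(B),\quad 0\le m\le N,
\]
and $Z$ is a product of the same kind with $N-m$ factors $L_j$. At least one of $Y^*$ and $Z^*$ vanishes on $L^2M\otimes(\text{level }0)$. Hence $W$ has trace zero.

For the estimate, let $\iota:\cF\to L^2M\otimes\cF$ be given by $\iota\xi=\hat1\otimes\xi$, so that $E(W)=\iota^*W\iota$. It suffices to show that $\|Y^*\iota\|^2\leq\rho^m$. The same bound then applies to $Z$, and $\|\iota^*YZ^*\iota\|\le\rho^{N/2}$.

Write $Y=\sum_ax_a\otimes V_a$, where $V_a=\ell_{(a_1,k_1)}d_1\cdots\ell_{(a_m,k_m)}d_m$. The $V_a$ are isometries with pairwise orthogonal ranges. Therefore
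\[
\|Y^*\iota\|^2=\Big\|\sum_{a,a'}\tau(x_ax_{a'}^*)V_aV_{a'}^*\Big\|
\]
is the norm of the Gram matrix of the vectors $x_a^*\hat1\in L^2M$. Let $p_0$ be the projection onto $\mathbb C\hat1$. The norm of the Gram matrix equals
\[
\Big\|\sum_ax_a^*p_0x_a\Big\|=\|\Phi^m(p_0)\|\leq\|\Phi^m(p_0)\|_{\rm HS}\leq\rho^m.\qedhere
\]
\end{proof}

Let $G$ be the free product of four groups of order two, with generators $s_0,s_1,s_2,s_3$, and let $H=\{e,s_0\}$. We identify $\F_2$ with the subgroup freely generated by $s_1s_2$ and $s_2s_3$.

\begin{lem}\label{lem:almost}
Suppose that $M$ has no amenable direct summand. Let $q\in B$ be a symmetry with $\tau(q)=0$, and let $\eta>0$. There is a homomorphism $\pi:G\to\cU(M\ovt\widetilde B)$ such that $\pi(s_0)=\one\otimes q$, such that $\pi(\gamma)$ has trace zero for every $\gamma\notin H$, and such that
\[
\sum_{\gamma\in G\setminus H}\|E(\pi(\gamma))\|\leq\eta .
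\]
\end{lem}

\begin{proof}
Choose $\rho>0$ so small that $2\sum_{k\geq1}(24\sqrt\rho)^k\leq\eta$. The conclusion passes to direct sums, on which $E$ is a convex combination of the partial traces of the summands. By Lemma \ref{lem:gap}, we may thus assume that $M$ contains elements $x_i$ satisfying all the hypotheses of Lemma \ref{lem:wick}. The semicircle law has no atom at $0$, so $\sgn(S_j)$ is a symmetry. Define $\pi(s_0)=\one\otimes q$ and $\pi(s_j)=\sgn(S_j)$ for $j=1,2,3$.

Put $\kappa=2\sqrt\rho\leq\frac12$. If $f$ is a bounded Borel function with mean zero for the semicircle law, expand it as $f=\sum_{n\geq1}a_nP_n$ in $L^2$ and set $|f|_\kappa=\sum_n|a_n|\kappa^n$. Let $b_r$ and $j_r$ be as in the definition of a reduced product. We claim that
\[
W=b_0f_1(S_{j_1})b_1\cdots f_k(S_{j_k})b_k
\]
has trace zero and satisfies $\|E(W)\|\leq\prod_r|f_r|_\kappa$ for all such functions $f_1,\dots,f_k$. For polynomials this follows from Lemma \ref{lem:wick}, since $N+1\leq2^N$. We pass to general functions one variable at a time. When $f_r$ is approximated by its partial sums and the other functions are fixed, the products converge in $\|\cdot\|_2$. As operator norm balls are $\|\cdot\|_2$-closed, the claim follows.

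The function $\sgn$ has $L^2$-norm one, so $|\sgn|_\kappa\leq\sum_{n\ge1}\kappa^n\leq4\sqrt\rho$. Every $\gamma\notin H$ has a reduced expression
\[
\gamma=s_0^{\varepsilon_0}s_{j_1}s_0^{\varepsilon_1}\cdots s_{j_k}s_0^{\varepsilon_k},
\]
with $k\geq1$, $j_r\in\{1,2,3\}$ and $\varepsilon_r\in\{0,1\}$, where $\varepsilon_r=1$ whenever $j_r=j_{r+1}$. By the claim, $\pi(\gamma)$ has trace zero and $\|E(\pi(\gamma))\|\leq(4\sqrt\rho)^k$. For each $k$ there are at most $3^k2^{k+1}=2\cdot6^k$ such elements. Summing over $k$ finishes the proof.
\end{proof}

We now turn to the correction of partial traces.

\begin{defn}
Let $\cX(B)$ be the real Banach space of functions $f:\F_2\setminus\{e\}\to B$ such that
\[
\tau(f(h))=0,\qquad f(h^{-1})=f(h)^*,\qquad \|f\|_1=\sum_h\|f(h)\|<\infty .
\]
A homomorphism $U:\F_2\to\cU(M\ovt B)$ is \textit{admissible} if the function
\[
D_U(h)=E(U_h),\qquad h\neq e,
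\]
belongs to $\cX(B)$. We call $D_U$ the \textit{defect} of $U$.
\end{defn}

Our goal is an admissible homomorphism with defect zero. Suppose that $(z_n)$ is a partition of unity in $M$, and that $U^{(n)}:\F_2\to\cU(z_nMz_n\ovt B)$ are admissible with uniformly bounded defects. Then $U=\bigoplus_nU^{(n)}$ is admissible and
\begin{equation}\label{eq:convex}
D_U=\sum_n\tau(z_n)D_{U^{(n)}} .
\end{equation}

For $g\in\F_2\setminus\{e\}$, $\zeta\in\{1,i\}$ and a symmetry $q\in B$ of trace zero, define
\[
f_{g,\zeta,q}=\zeta q\,\delta_g+\bar\zeta q\,\delta_{g^{-1}}\in\cX(B).
\]
For the rest of this section we fix $t=1/100$.

\begin{lem}\label{lem:shape}
Suppose that $M$ has no amenable direct summand. For all $g,\zeta,q$ as above, there is an admissible $U:\F_2\to\cU(M\ovt\widetilde B)$ with $\|D_U-tf_{g,\zeta,q}\|_1\leq t/3$.
\end{lem}

\begin{proof}
Take $\pi$ from Lemma \ref{lem:almost} with $\eta=t/20$, and extend it to the Banach $*$-algebra $\ell^1G$. The element
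\[
X=\zeta\,g^{-1}s_0-\bar\zeta\,s_0g\in\ell^1G
\]
satisfies $X^*=-X$ and has norm $2$. Define
\[
U_h=\pi\big(\exp(-tX)\,h\,\exp(tX)\big),\qquad h\in\F_2 .
\]
This homomorphism is unitarily conjugate to $\pi|_{\F_2}$, so $U_h$ has trace zero for $h\neq e$.

For $a,b\in\ell^1G$ and $h\in\F_2\setminus\{e\}$, put $R(a,b)(h)=E(\pi(ahb))$. For $\alpha,\beta\in G$ the map $h\mapsto\alpha h\beta$ is injective, and $\sum_{\gamma\in G}\|E(\pi(\gamma))\|\leq2+\eta\leq3$. Hence
\[
\|R(a,b)\|_1\leq3\|a\|_{\ell^1}\|b\|_{\ell^1}.
\]
In particular $U$ is admissible, and
\[
D_U=\sum_{m,n\geq0}\frac{(-t)^mt^n}{m!\,n!}R(X^m,X^n).
\]

The term with $m=n=0$ has norm at most $\eta$. The terms with $m+n\geq2$ have total norm at most
\[
3(\exp(4t)-1-4t)\leq24t^2\exp(4t)\leq t/4 .
\]
The terms with $m+n=1$ add up to the function $h\mapsto tE(\pi(hX-Xh))$, where
\[
hX-Xh=\zeta\,hg^{-1}s_0-\bar\zeta\,hs_0g-\zeta\,g^{-1}s_0h+\bar\zeta\,s_0gh .
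\]
The first of these four group elements lies in $H$ only when $h=g$, and the last only when $h=g^{-1}$. In both cases it equals $s_0$. The two middle elements never lie in $H$, since $g,h\neq e$. So the terms with $m+n=1$ differ from $tf_{g,\zeta,q}$ by at most $4t\eta$ in norm. Finally, $\eta+4t\eta+t/4\leq t/3$.
\end{proof}

\begin{lem}\label{lem:hull}
If $B$ is a II$_1$ factor, then the unit ball of $\cX(B)$ is contained in the closed convex hull of the functions $f_{g,\zeta,q}$.
\end{lem}

\begin{proof}
We first show that every self-adjoint contraction $y\in B$ of trace zero is a norm limit of convex combinations of symmetries of trace zero. By approximation, we may assume that $y=\sum_ky_kp_k$, where $(p_k)$ is a finite partition of unity and $y_k\in[-1,1]$. Choose a trace-preserving unital copy of $L^\infty(\mathbb R/\mathbb Z)$ in each $p_kBp_k$, and an arc $J_k\subset\mathbb R/\mathbb Z$ of length $(1+y_k)/2$. For $\phi\in\mathbb R/\mathbb Z$, let $q_\phi$ be the symmetry that equals $2\cdot\one_{J_k+\phi}-1$ in the $k$th corner. Then $\tau(q_\phi)=\tau(y)=0$. The average of $q_\phi$ over $\phi\in\frac1n\mathbb Z/\mathbb Z$ is within $2/n$ of $y$ in norm.

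Now let $f\in\cX(B)$ with $\|f\|_1\le1$. Choose one element $g$ from each pair $\{g,g^{-1}\}$, and write $f(g)=y_g+iy_g'$ with $y_g,y_g'$ self-adjoint of trace zero. Then
\[
f=\sum_g\big(y_g\delta_g+y_g\delta_{g^{-1}}\big)+\sum_g\big(iy'_g\delta_g-iy'_g\delta_{g^{-1}}\big),
\]
and $\sum_g(\|y_g\|+\|y_g'\|)\leq\|f\|_1\leq1$. The convex hull contains $0$, because $f_{g,\zeta,-q}=-f_{g,\zeta,q}$. The lemma now follows from the first paragraph.
\end{proof}

\begin{prop}\label{prop:step}
Suppose that $M$ has no amenable direct summand and that $B$ is a II$_1$ factor. For every $f\in\cX(B)$ with $\|f\|_1\leq t$, there is an admissible $U:\F_2\to\cU(M\ovt\widetilde B)$ with $\|D_U-f\|_1\leq t/2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:hull}, $f$ is within $t/6$ of a finite convex combination $\sum_kw_k\,tf_{g_k,\zeta_k,q_k}$ with all $w_k>0$. Since $M$ is diffuse, it has a partition of unity $(z_k)$ with $\tau(z_k)=w_k$. Apply Lemma \ref{lem:shape} to $z_kMz_k$ and $(g_k,\zeta_k,q_k)$, and take the direct sum. By \eqref{eq:convex}, its defect is within $t/3+t/6$ of $f$.
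\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Suppose that (a) holds. Put $Q_0=L\F_\infty$ and $Q_n=\widetilde{Q_{n-1}}=Q_{n-1}*L\F_\infty$. Let $Q\cong L\F_\infty$ be the tracial completion of $\bigcup_nQ_n$. Choose a partition of unity $(z_n)_{n\geq1}$ in $M$ with $\tau(z_n)=2^{-n}$.

We construct admissible homomorphisms $U^{(n)}:\F_2\to\cU(z_nMz_n\ovt Q_n)$ such that
\[
r_n=\sum_{k=1}^n2^{-k}D_{U^{(k)}}\in\cX(Q_n)\quad\text{satisfies}\quad\|r_n\|_1\leq2^{-n-1}t .
\]
Start with $r_0=0$. Given $r_{n-1}$, the function $f=-2^nr_{n-1}\in\cX(Q_{n-1})$ has norm at most $t$. Proposition \ref{prop:step}, applied to $z_nMz_n$ and $B=Q_{n-1}$, gives $U^{(n)}$ with $\|D_{U^{(n)}}-f\|_1\leq t/2$. Then $r_n=2^{-n}(D_{U^{(n)}}-f)$ satisfies the required bound.

The defects $D_{U^{(n)}}$ have norm at most $3t/2$. By \eqref{eq:convex}, the direct sum $U=\bigoplus_nU^{(n)}:\F_2\to\cU(M\ovt Q)$ has defect $\lim_nr_n=0$. Since $Q$ embeds into $L\F_2$, this proves (b).

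It is clear that (b) implies (c). Suppose that (c) holds, and let $U_g\in M\ovt Q$ be the image of $g\in\F_2$. After enlarging $Q$, we may assume that it is a II$_1$ factor. Put $\cN=\cB(L^2M)\ovt Q$. For $x\in\cU(M)$, let $p_x$ be the projection onto $\mathbb C\hat x$. For $g\neq e$ we have
\[
(p_x\otimes\one)U_g(p_x\otimes\one)=p_x\otimes E\big((x^*\otimes\one)U_g(x\otimes\one)\big)=p_x\otimes E(U_g)=0 .
\]
The projections $p_x\otimes\one$ have finite trace and supremum $\one$. By Lemma \ref{lem:domain}, the action $\Ad U$ on $\cN$ has a fundamental domain. If $M$ had an amenable direct summand, then $\cB(L^2M)$ would carry an $M$-central state that is normal on $M$. This contradicts Lemma \ref{lem:mean}, so (a) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
For each vertex $v$, Theorem \ref{main theorem} gives a homomorphism $U^v:\F_2\to\cU(M_v\ovt Q_v)$ with defect zero, where $M_v$ is the vertex algebra. Let $Q$ be the tensor product of the $Q_v$. Inside $M\ovt Q$, the ranges of $U^v$ and $U^w$ commute when $v$ and $w$ are adjacent. So the $U^v$ define a homomorphism $U:\Gamma\to\cU(M\ovt Q)$.

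Write a nontrivial element of $\Gamma$ as a reduced word $g_1\cdots g_k$, with $g_r\neq e$ in the vertex group at $v_r$. Since $E(U_{g_r})=0$, Kaplansky's density theorem shows that $U_{g_r}$ is a bounded strong limit of finite sums of elements $x\otimes y$ with $x\in M_{v_r}$ and $\tau(x)=0$. In a graph product, a product of centered elements along a reduced word has trace zero \cite{CF17}. Hence $E(U_{g_1}\cdots U_{g_k})=0$.
\end{proof}

\section{Irreducible Free Group Factors}

We will use the following special case of \cite[Theorem 1.1]{IPP08}. Let $N=N_1*_MN_2$ be a tracial amalgamated free product. Suppose that a von Neumann subalgebra $C\subset N_1$ contains unitaries $w_n$ with $\|E_M(xw_ny)\|_2\to0$ for all $x,y\in N_1$. Then $C'\cap N\subset N_1$.

\begin{proof}[Proof of Theorem \ref{thm:relative}]
An $M$-central state restricts to the unique tracial state of $M$. So (a) and (b) exclude each other by Lemma \ref{lem:mean}. Suppose that (a) fails, and fix a faithful normal semi-finite trace $\Tr$ on $\cM$.

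The conjugation representation of $\cU(M)$ on $L^2(\cM,\Tr)$ has no almost invariant vectors, since a limit of the corresponding vector states would be $M$-central. Hence there are $u_1,\dots,u_n\in\cU(M)$ such that
\[
\Psi=\frac1{2n+1}\Big(\id+\sum_{i=1}^n(\Ad u_i+\Ad u_i^*)\Big)
\]
has norm less than $1$ on $L^2\cM$. Choose $k$ with $\|\Psi^k\|\leq1/8$, and choose unitaries $v_1,v_2,\dots$ that generate $M$. The map
\[
\Phi=\frac78\Psi^k+\frac18\sum_{m\geq1}2^{-m}\,\frac{\Ad v_m+\Ad v_m^*}2
\]
has norm at most $1/4$ on $L^2\cM$. By \eqref{eq:reim}, we can write $\Phi(T)=\sum_ix_iTx_i$, where the $x_i$ are self-adjoint, generate $M$, and satisfy $\sum_ix_i^2=\one$ and $\sum_i\|x_i\|^2<\infty$.

Take $B=\mathbb C$, so that $Q=\widetilde B=L\F_\infty$, and define $L_j$ and $S_j$ as in Section 3. By Lemma \ref{lem:wick}, $A=W^*(S_1,S_2)$ is isomorphic to $L\F_2$. A word $\alpha\in\{1,2\}^N$ is a concatenation of maximal constant blocks $j_1^{n_1}\cdots j_r^{n_r}$, and we put $W_\alpha=P_{n_1}(S_{j_1})\cdots P_{n_r}(S_{j_r})$. These elements form an orthonormal basis of $L^2A$, and they span the algebra of polynomials in $S_1$ and $S_2$.

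Let $p\in\cM$ be a finite-trace projection. The expansion in the proof of Lemma \ref{lem:wick} shows that $W_\alpha(\xi\otimes\Omega)=L_{\alpha_1}\cdots L_{\alpha_N}(\xi\otimes\Omega)$ for $\xi\in L^2\cM$. Therefore
\[
\|(p\otimes\one)W_\alpha(p\otimes\one)\|_2^2=\sum_{a\in\mathbb N^N}\|px_ap\|_2^2=\langle\Phi^N(p),p\rangle\leq4^{-N}\Tr(p).
\]
There are $2^N$ words of length $N$, so the sum over all $\alpha$ is at most $2\Tr(p)$. By Lemma \ref{lem:domain}, the action of $\F_2\subset\cU(A)$ on $\cM\ovt Q$ has a fundamental domain.

It remains to prove irreducibility. For $j=1,2,3$, let $Q^j$ be generated by the elements $c_{(i,j)}$. Then $M\ovt Q$ is the free product of the algebras $M\ovt Q^j$ with amalgamation over $M$, and $E_M=\id\otimes\tau$. If $a,b\in Q^j$ are polynomials in the $c_{(i,j)}$, then
\[
E_M\big((\one\otimes a)P_m(S_j)(\one\otimes b)\big)=0\quad\text{for }m>\deg a+\deg b,
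\]
because $P_m(S_j)$ maps $L^2M\otimes\Omega$ into $L^2M\otimes(\text{level }m)$. Thus $w\mapsto E_M((\one\otimes a)w(\one\otimes b))$ is an $L^2$-bounded map of finite rank on $W^*(S_j)$. Let $(w_n)$ be a weakly null sequence of unitaries in the diffuse algebra $W^*(S_j)$. By $M$-bimodularity and density, $\|E_M(xw_ny)\|_2\to0$ for all $x,y\in M\ovt Q^j$. The result of \cite{IPP08} quoted above now gives
\[
A'\cap(M\ovt Q)\subset(M\ovt Q^1)\cap(M\ovt Q^2)=M\otimes\one .
\]
An element of $M\otimes\one$ that commutes with $S_1=\sum_ix_i\otimes c_{(i,1)}$ commutes with every $x_i$. It is therefore a scalar, and (b) holds.
\end{proof}

\end{document}
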